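\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{microtype,amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\renewcommand\phi\varphi
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\cM{\mathcal{M}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\sA{\mathsf{A}}
\newcommand\sB{\mathsf{B}}
\newcommand\ii{\mathbf{i}}
\DeclareMathOperator\Err{Err}
\DeclareMathOperator\dist{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Sums of two totients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We show that every sufficiently large even number is a sum of two values of Euler's function. Up to finitely many cases, this answers a question of Erd\H{o}s and Moser, who proposed it as a weak form of Goldbach's conjecture. In fact, every large odd number is the sum of a prime and a totient. The same statements hold for the sum-of-divisors function. \end{abstract}
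\maketitle

\section{Introduction}
A \textsf{totient} is a value of Euler's function $\phi$. Since $\phi(p)=p-1$ for primes $p$, Goldbach's conjecture says that for every positive even integer $n$, the equation
\begin{equation}\label{eq:EM} \phi(a)+\phi(b)=n \end{equation}
has a solution in primes $a,b$. Erd\H{o}s and Moser asked whether one can prove that \eqref{eq:EM} is solvable when $a$ and $b$ are allowed to be composite; see Guy \cite[\S C1]{guy}.

The relaxation buys less than one might expect. Erd\H{o}s \cite{erdos} showed that there are only $x/(\log x)^{1+o(1)}$ totients up to $x$ (see Ford \cite{ford} for the order of magnitude). Moreover, if $n>2$ and $n\equiv 2\pmod 4$, then one summand in \eqref{eq:EM} is $2$ mod $4$ and so has the form $p^{k-1}(p-1)$. Thus primes cannot be avoided.

What was known about \eqref{eq:EM} seems to come entirely from the Goldbach problem. By Montgomery and Vaughan \cite{MV}, it is solvable for all but $O(x^{1-c})$ even $n\le x$, for some $c>0$. By Vinogradov's three primes theorem, every large even number is a sum of three totients. Chen's theorem \cite{chen} does not apply, since $qr-1$ need not be a totient when $q,r$ are prime. There has been more progress on related problems with no prescribed target $n$. Ford and Konyagin \cite{FK} study the numbers that are infinitely often a difference of two totients, and it follows from work of Richter and Ter\"av\"ainen \cite{RT} that $\phi(p)=\phi(qr)$ has infinitely many solutions in primes.

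We prove the following.

\begin{thm}\label{thm:main} Let $f$ be either $\phi$ or the sum-of-divisors function $\sigma$. For every sufficiently large odd integer $N$, there are at least $N\exp(-(\log N)^{2/5})$ primes $p$ such that
\[ N=p+f(b) \]
for some squarefree integer $b$.
\end{thm}

Taking $N=n+1$ shows that \eqref{eq:EM} is solvable, with $a$ prime, for every large even $n$. Taking $N=n-1$ does the same for $\sigma(a)+\sigma(b)=n$. It also follows that the totients form an asymptotic additive basis of order exactly $3$. Indeed, $1$ is a totient, so three summands suffice. Two do not, because $1$ is the only odd totient and the totients have density zero.

The theorem has two limitations. Our lower bound on $N$ is enormous and, since we use Siegel's theorem, ineffective. So we do not exclude finitely many exceptions to \eqref{eq:EM}. Also, the integers $b$ that we construct have on the order of $(\log N)^{1/8}$ prime factors. The proof needs this freedom and says nothing about Goldbach's conjecture itself.

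Here is an outline of the argument. Write $f(p)=p-h$, where $h=\pm1$. We construct a small modulus $M$, coprime to $N$, with many divisors $d$ for which $M/2d$ is a value of $f$. If $u$ is large and $2du+h$ is prime for even one of these $d$, then $Mu=(2du)(M/2d)$ is a value of $f$, by multiplicativity. We therefore count the $u$ for which $N-Mu$ and $2du+h$ are both prime, on average over $d$. Vaughan's identity, applied to $2du+h$, gives a main term and a bilinear remainder. Proposition \ref{prop:bilinear} shows that the remainder cancels when $d$ runs over a certain family of multipliers. That family is far too large for all of its members to divide $M$. However, the cancellation survives when we pass to products of $100$ multipliers, each taken from a short random list, and these products can all be made to divide $M$. (Looking for primes $du+1$ with $d$ dividing a number that has many divisors is an idea going back to Prachar \cite{prachar}; see also \cite{AGP}.)

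Proposition \ref{prop:bilinear} is modeled on the Type II estimate in OpenAI's preprint on the prime factors of $p-1$ \cite[\S3]{openai}, which in turn has precedents in \cite{HRad,pilatte}. From \cite{openai} we take the reduction to a determinant equation, the subtraction of a major arc kernel, the padding by auxiliary factors, the removal of thin lattices, and the use of high moments in which each prime contributes a random line. The estimate there concerns $h=1$ and uses all the primes in given ranges. We need both signs and sparser sets of multipliers, so we give a complete proof and assume no result of \cite{openai}. Our new device is to give the multiplier one prime factor much larger than the others. Divisibility by that prime acts as a random sampling of rows and columns of a matrix (compare \cite{RV}), and the matrix Chernoff inequality then replaces the combinatorial analysis of closed walks.

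\subsection*{Notation and conventions} The letters $p,p'$ denote primes. We write $m\sim M$ for $M<m\le 2M$, and $e(\theta)=\exp(2\pi i\theta)$. The divisor function is $\tau$, the von Mangoldt function is $\Lambda$, and $\E$ denotes expectation. The norm of a matrix is its $\ell^2$ operator norm. Implied constants are absolute, except that they may depend on parameters described as fixed.

\section{Preparation}
In this section and the next, $h\in\{1,-1\}$ and $X$ is a large real number. We put
\begin{equation}\label{eq:params} K=3000,\quad L=\log X,\quad R=X^{1/10},\quad y=L^{10K},\quad Z=y^K,\quad Y=\exp(L^{1/4}). \end{equation}
Thus $Z$ is a fixed power of $L$, while $L=Y^{o(1)}$ and $Y=R^{o(1)}$. For $k>R$, Vaughan's identity reads $\Lambda(k)=\Lambda^\sharp(k)+\Lambda^\flat(k)$, where
\begin{align*} \Lambda^\sharp(k)&=\sum_{m\mid k,\ m\le R}\mu(m)\log\frac km-\sum_{\substack{mm'\mid k\\ m,m'\le R}}\mu(m)\Lambda(m'),\\
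\Lambda^\flat(k)&=\sum_{\substack{mn=k\\ m,n>R}}\mu(m)\sum_{j\mid n,\ j>R}\Lambda(j). \end{align*}
Note that $|\Lambda^\flat(k)|\le\tau(k)\log k$.

\subsection{Divisor sums, lattices, and matrices}
We begin with a special case of Shiu's theorem \cite{shiu} and with the classical reduction theory of plane lattices.

\begin{lem}\label{lem:shiu} Fix $j\ge1$. For $x\ge2$ and $q\le x^{1/2}$,
\[ \sum_{\substack{k\le x\\ k\equiv h\ (\mathrm{mod}\ q)}}\tau(k)^j\ll\frac xq(\log x)^{2^j-1}. \]
\end{lem}

\begin{lem}\label{lem:gauss} A lattice in a Euclidean plane has a basis $b_1,b_2$, of either orientation, whose lengths $\lambda_1\le\lambda_2$ are its successive minima. The product $\lambda_1\lambda_2$ has the order of the covolume, and $\|z_1b_1+z_2b_2\|\gg|z_1|\lambda_1+|z_2|\lambda_2$.
\end{lem}

We use two elementary bounds for $\|\sA\|^2$. It is at most the sum of the squared absolute values of the entries of $\sA$. It is also at most the largest absolute row sum times the largest absolute column sum (\textsf{Schur's test}), and this holds for block matrices with norms in place of absolute values. We also need the matrix Chernoff inequality.

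\begin{lem}\label{lem:chernoff} Let $\mathsf X_i$ be finitely many independent random positive semidefinite $n\times n$ matrices with $\|\mathsf X_i\|\le\rho$ and $\|\E\sum_i\mathsf X_i\|\le\nu$. Then $\|\sum_i\mathsf X_i\|\le 8\nu+\rho L$, except with probability at most $n\exp(-L)$.
\end{lem}

This follows from Tropp's \cite[Theorem 1.1]{tropp}, which bounds the probability that $\|\sum_i\mathsf X_i\|\ge t$ by $n(\mathrm e\nu/t)^{t/\rho}$ for $t\ge\nu$. We will use it with $n=1$ as well.

\subsection{The main term}
By the prime number theorem for progressions and Page's theorem \cite[Chapters 14 and 20]{davenport}, there is an absolute $c>0$ such that
\begin{equation}\label{eq:pnt} \max_{x\le X}|\psi(x,\chi)|\ll X\exp(-c\sqrt L) \end{equation}
for all nonprincipal primitive $\chi$ of conductor at most $\exp(\sqrt L)$, with at most one exception, which is real. Let $q_X$ be the conductor of the exception, or $1$ if there is none. Put
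\[ \Err(q)=\max_{x\le X}\max_{\gcd(a,q)=1}\left|\psi(x;q,a)-\frac x{\phi(q)}\right|. \]

\begin{lem}\label{lem:BV} If $1\le s\le\exp(L^{2/5})$ and the odd part of $s$ is coprime to $q_X$, then
\[ \sum_{m\le R^2}\Err(sm)\ll\frac X{sL^5}. \]
\end{lem}

\begin{proof} For $q\le X^{1/4}$, orthogonality gives
\[ \Err(q)\ll L^2+\frac1{\phi(q)}\Big(X\exp(-c\sqrt L)+\sum_\chi\max_{x\le X}|\psi(x,\chi)|\Big), \]
where $\chi$ runs over the nonprincipal primitive characters of conductor dividing $q$. Only the sum on $\chi$ needs attention. Put $F=\exp(L^{9/20})$. By the mean value theorem underlying the Bombieri--Vinogradov theorem \cite[Chapter 28]{davenport}, conductors exceeding $F$ contribute $\ll(X/F+X^{5/6})L^{O(1)}$, even after summing over all $q\le X^{1/4}$. By \eqref{eq:pnt}, the other nonexceptional characters contribute $\ll F^2LX\exp(-c\sqrt L)$. Both bounds are acceptable.

The exceptional character occurs only when the odd part of $q_X$, which is at least $q_X/8$, divides $m$. The sum of $1/\phi(sm)$ over these $m$ is $\ll L^2/sq_X$. If $q_X>L^{10}$, the trivial bound for $\psi(x,\chi)$ now suffices. Otherwise we apply the Siegel--Walfisz theorem.
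\end{proof}

\begin{lem}\label{lem:main} Let $s,t$ be coprime integers, with $|s|$ satisfying the hypotheses of Lemma \ref{lem:BV}. Let $d\le\exp(L^{2/5})$ be a positive integer with $\Delta:=2dt-hs\ne0$. Suppose that $U\ge X/(3|s|)$ and that $0\le su+t\le X$ for all real $u\in[U,2U]$. If $X$ is large, then
\[ \sum_{u\sim U}\Lambda(su+t)\Lambda^\sharp(2du+h)\ge U. \]
\end{lem}

\begin{proof} The condition $m\mid 2du+h$ is impossible unless $\gcd(m,2d)=1$. In that case it places $su+t$ in one class modulo $|s|m$, and this class is reduced exactly when $\gcd(m,\Delta)=1$. So for $m\le R^2$ and any interval $I\subset(U,2U]$,
\begin{equation}\label{eq:typeI} \sum_{u\in I,\ m\mid 2du+h}\Lambda(su+t)=\frac{|s|}{\phi(|s|)}\,g(m)|I|+O(\Err(|s|m)+L^2), \end{equation}
where $g(m)=\phi(|s|)/\phi(|s|m)$ if $\gcd(m,2d\Delta)=1$, and $g(m)=0$ otherwise. The function $g$ is multiplicative, with $g(2)=0$, $g(p)\in\{0,\frac1p,\frac1{p-1}\}$, and $g(p^j)=g(p)p^{1-j}$. All but $O(L)$ primes have $g(p)=\frac1{p-1}$. Hence
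\[ \sum_m\frac{\mu(m)g(m)}{m^z}=\frac{G(z)}{\zeta(1+z)},\qquad G(z):=\prod_p\frac{1-g(p)p^{-z}}{1-p^{-1-z}}, \]
where $G$ is holomorphic and $\ll(\log L)^{O(1)}$ for $\Re z\ge-1/\log L$. Also,
\[ G(0)\ge2\prod_{p>2}(1-(p-1)^{-2})>1.3. \]
Put $\epsilon=\exp(-L^{1/3})$. Perron's formula and the classical zero-free region for $\zeta$ give
\[ \sum_{m\le w}\mu(m)g(m)\ll\epsilon\quad(R^{1/2}\le w\le R),\qquad -\sum_{m\le R}\mu(m)g(m)\log m=G(0)+O(\epsilon). \]
The first estimate also holds, uniformly, if $m$ is required to be coprime to a given prime $p$. Treating $p\le R^{1/2}$ and $p>R^{1/2}$ separately, we deduce that for $j\ge1$,
\[ \sum_{m\le R}\mu(m)g(mp^j)=g(p^j)\Big(\sum_{\substack{m\le R\\p\nmid m}}\mu(m)g(m)-\frac1p\sum_{\substack{m\le R/p\\p\nmid m}}\mu(m)g(m)\Big)\ll\epsilon g(p^j). \]
Now insert the definition of $\Lambda^\sharp$ and apply \eqref{eq:typeI}, removing the factor $\log(2du+h)$ by partial summation. The coefficients are $O(L)$, so the errors total $o(U)$ by Lemma \ref{lem:BV}. The main terms total $(G(0)+o(1))U|s|/\phi(|s|)$.
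\end{proof}

\subsection{Bilinear sums}
Let $M_1,M_2\ge R$, with $x:=M_1M_2\le X^3$. Let $\beta$ be real-valued with $|\beta|\le1$, and put
\begin{equation}\label{eq:cdef} c(k)=\sum_{\substack{mn=k\\m\sim M_1,\ n\sim M_2}}\mu(m)\beta(n). \end{equation}
We recall two standard estimates. For fixed $A,B$,
\begin{equation}\label{eq:VK} \sum_{\substack{m\sim M_1\\m\equiv b\ (\mathrm{mod}\ q)}}\frac{\mu(m)}{m^{1+it}}\ll L^{-A}\qquad(q\le L^B,\ b\in\Z,\ |t|\le x^2). \end{equation}
This follows from the Vinogradov--Korobov zero-free region and Siegel's theorem; see \cite[\S2]{MRT}. Also, van der Corput's derivative tests \cite[Chapter 8]{IK} give an absolute $\delta>0$ with
\begin{equation}\label{eq:vdC} \sum_{n\sim M_2}n^{it}\ll\frac{M_2}{1+|t|}+M_2^{1-\delta}\qquad(|t|\le M_2^{61}). \end{equation}
The next lemma is proved by the method of Matom\"aki and Radziwi\l\l\ \cite{MR}.

\begin{lem}\label{lem:major} Fix $A,B>0$. Let $a,q\le L^B$ be positive integers, let $b\in\Z$, and let $\cP$ be any set of primes in $(Y,2Y]$. Put $S_{a,\cP}(\theta)=\sum_{p\in\cP}\sum_kc(k)e(\theta ap(k-h))$. Then
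\[ \int_0^1|S_{a,\cP}(\theta)|^2\,d\theta\ll xYL^4\qquad\text{and}\qquad\int_{|\theta-b/q|\le L^B/Y}|S_{a,\cP}(\theta)|^2\,d\theta\ll xYL^{-A}. \]
\end{lem}

\begin{proof} An integer has $O(L)$ representations as $ap(k-h)$ with $c(k)\ne0$, and $\sum_kc(k)^2\ll xL^3$. So the first bound follows from Parseval's identity.

For the second, write $\theta=b/q+\omega$. Split $p,m,n$ into classes mod $q$, and split the range of $p$ into intervals $(p_0,p_0+Y/(aL^B)]$. There are $L^{O(1)}$ pieces. In each, expand $e(-\omega ha(p-p_0))$ in its Taylor series; the argument is bounded, so this separates $\omega$ from $p$ at bounded cost. After rescaling $\omega$ by $a$, it suffices to show that for every fixed $A$,
\[ I:=\int_{|\omega|\le T/xY}\Big|\sum_rs(r)e(\omega r)\Big|^2d\omega\ll xYL^{-A},\qquad T:=xL^{2B}. \]
Here $\sum_rs(r)r^{-1-it}=F_0(t)F_1(t)F_2(t)$, where $F_1$ is a sum as in \eqref{eq:VK},
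\[ F_0(t)=\sum_{p\sim Y}\gamma(p)p^{-1-it},\qquad F_2(t)=\sum_{n\sim M_2}\beta'(n)n^{-1-it},\qquad|\gamma|,|\beta'|\le1. \]

By duality, $I^{1/2}=|\sum_rs(r)\Psi(r)|$ for a function $\Psi$ on $\R$ with $\|\Psi\|_2=1$ and $\|\Psi'\|_2\ll T/xY$. Take a fixed smooth $\Psi_0$ supported in $[\frac12,9]$ and equal to $1$ on $[1,8]$, and define $\Psi_1(\log r)=r\Psi(r)\Psi_0(r/xY)$. Then $\|\Psi_1\|_2^2+T^{-2}\|\Psi_1'\|_2^2\ll xY$. Fourier inversion for $\Psi_1$ and Cauchy--Schwarz yield
\begin{equation}\label{eq:mellin} I\ll xY\int_\R|F_0(t)F_1(t)F_2(t)|^2\frac{dt}{1+t^2/T^2}. \end{equation}
We have $F_0\ll1$, and the mean value theorem \cite[Theorem 9.1]{IK} gives $\int_{-T'}^{T'}|F_1F_2|^2\ll(T'/x+1)L^3$. So the range $|t|>x^2$ is negligible in \eqref{eq:mellin}. So is the set where $|F_0(t)|\le L^{-C}$, if $C$ is fixed large enough.

What remains of the integral is $\ll\sum_{t\in\mathcal T}|F_1(t)F_2(t)|^2$, for a $1$-spaced set $\mathcal T\subset[-x^2,x^2]$ on which $|F_0|>L^{-C}$. Apply the discrete mean value theorem \cite[Theorem 9.4]{IK} to $F_0^k$, with $k=\lceil2\log x/\log Y\rceil\ll L^{3/4}$. The squared coefficients of $F_0^k$ sum to at most $k!\,Y^{-k}$, and so
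\[ \#\mathcal T\ll L^{2Ck+1}2^kk!=X^{o(1)}. \]
Schur's test for the Gram matrix of the vectors $(n^{it})_{n\sim M_2}$, together with \eqref{eq:vdC}, now gives $\sum_{t\in\mathcal T}|F_2(t)|^2\ll L+M_2^{-\delta}\#\mathcal T\ll L$. Bounding $F_1$ by \eqref{eq:VK} finishes the proof.
\end{proof}

Call a pair of sets $(\cL,\cP)$ \textsf{admissible at scale $X$} if
\begin{enumerate}
\item[(i)] $\cL$ consists of integers in $(y,2y]$ having no prime factor up to $y^{1/10}=L^K$,
\item[(ii)] $\cP$ consists of primes in $(Y,2Y]$, and
\item[(iii)] $(\#\cL)^K\#\cP\ge ZY/L$.
\end{enumerate}
A \textsf{random multiplier} is a product $d=\ell_1\cdots\ell_Kp$, with the $\ell_i\in\cL$ and $p\in\cP$ chosen independently and uniformly. Each element of $\cL$ has at most $10$ prime factors, counted with multiplicity. So for fixed $j$, an integer has $O(1)$ representations as a product of $j$ elements of $\cL\cup\cP$.

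Our main analytic tool is the following estimate, proved in \S\ref{sec:bilinear}.

\begin{prop}\label{prop:bilinear} If $(\cL,\cP)$ is admissible and $c$ is as in \eqref{eq:cdef}, then
\[ \sum_{u\in\Z}\Big|\sum_{\ell_1,\dots,\ell_K\in\cL}\ \sum_{p\in\cP}c(\ell_1\cdots\ell_Kpu+h)\Big|^2\ll xZYL^{2-K/10}. \]
\end{prop}

\begin{cor}\label{cor:flat} If $d$ is a random multiplier for an admissible pair and $1\le U\le X^2$, then
\[ \sum_{u\sim U}|\E\,\Lambda^\flat(2du+h)|^2\ll UL^{-290}. \]
\end{cor}

\begin{proof} Here $2du+h\asymp UZY$. On such integers, dyadic decomposition writes $\Lambda^\flat$ as a sum of $O(L)$ functions \eqref{eq:cdef} with $x\asymp UZY$, each multiplied by a constant of size $O(L)$. By Proposition \ref{prop:bilinear} and (iii), the sum is $\ll UL^{4}\cdot L^{2}\cdot L^{2-K/10}$.
\end{proof}

\section{Proof of Proposition \ref{prop:bilinear}}\label{sec:bilinear}
Let $\cM_k$ be the set of $k$-element multisets from $\cL$. We denote a multiset and the product of its elements by the same letter, and we write unions of multisets as products. Sums and counts are always over multisets. Thus the inner sum in the proposition is $\sum_{a\in\cM_K}w(a)\sum_pc(apu+h)$, with weights $1\le w(a)\le K!$. Here $a\asymp Z$ and $\#\cM_K\ll Z$.

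\subsection{Removing the major arcs}
Expand the square, with variables $a,p$ and $a',p'$. By (i), only $O(Z^2Y^2L^{-K})$ quadruples have $\gcd(ap,a'p')>1$. By Cauchy--Schwarz and Lemma \ref{lem:shiu}, each contributes $O(xL^3/ZY)$, so these may be discarded. For the other quadruples, the pairs $(k,k')=(a'p'u+h,\,apu+h)$ are exactly the solutions of $ap(k-h)=a'p'(k'-h)$.

In a uniformly random partition $\cP=\cP_1\sqcup\cP_2$, a given pair of distinct primes lies in $\cP_1\times\cP_2$ with probability $1/4$. So we may fix a partition and restrict to $p\in\cP_1$, $p'\in\cP_2$. For a finitely supported function $\kappa$ on $\Z$, put
\[ S(\kappa)=\sum_{\substack{a,a'\in\cM_K\\\gcd(a,a')=1}}w(a)w(a')\sum_{\substack{p\in\cP_1\\p'\in\cP_2}}\sum_{k,k'}c(k)c(k')\,\kappa\big(ap(k-h)-a'p'(k'-h)\big). \]
Our task is to bound $S(\kappa_0)$, where $\kappa_0$ is the indicator function of $\{0\}$.

Let $Q=Z^3$ and $W=\lfloor Y/Q^2\rfloor$, and let $\cF\subset\R/\Z$ be the set of fractions with denominator at most $Q$. Define
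\[ \kappa_1(j)=\frac{\mathbf 1_{1\le j\le W}}W\sum_{\rho\in\cF}e(\rho j),\qquad\kappa_2=\kappa_0-\kappa_1. \]
Then $|\kappa_1|\le Y^{-1+o(1)}$. Write $\hat\kappa(\theta)=\sum_j\kappa(j)e(-j\theta)$. The set $\cF$ has at most $Q^2$ points, and they are $Q^{-2}$-spaced. So the points other than the one nearest $\theta$ contribute $O(Q^4/W)$ to $\hat\kappa_1(\theta)$, and
\begin{equation}\label{eq:hats} \hat\kappa_1(\theta)\ll\min\Big\{1,\frac{Q^2}{W\dist(\theta,\cF)}\Big\},\qquad\hat\kappa_2(\theta)\ll\min\{1,W\dist(\theta,\cF)\}+Y^{-1/2}. \end{equation}
For given $a,a'$, the inner sum in $S(\kappa_1)$ is $\int_0^1\hat\kappa_1S_{a,\cP_1}\overline{S_{a',\cP_2}}$. Split the integral according to whether $\dist(\theta,\cF)\le L^B/Y$. With $A,B$ fixed and large, Lemma \ref{lem:major} gives
\[ S(\kappa_1)\ll Z^2(Q^2L^{-A}+Q^4L^{4-B})xY\ll xY, \]
which is acceptable.

It remains to bound $S(\kappa_2)$. For this we use only that $c$ is the convolution of two real sequences bounded by $1$, say $\alpha(m)$ for $m\sim M_1$ and $\beta(n)$ for $n\sim M_2$. By symmetry, we may then assume $M_1\le M_2$.

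\subsection{Padding}
Put $J=\lfloor L^{1/5}\rfloor$. The products of the members of $\cM_J$ lie in $(y^J,2^Jy^J]$. So we can choose $H$ such that $\cE:=\{E\in\cM_J:E\sim H\}$ has at least $\#\cM_J/J$ elements. Let $\cD=\{Ea:E\in\cE,\ a\in\cM_K\}\subset\cM_{J+K}$. Since $\#\cM_k=\binom{\#\cL+k-1}k$,
\begin{equation}\label{eq:ratio} \frac{\#\cD}{\#\cE}\le J\prod_{i=1}^K\frac{\#\cL+J+i-1}{J+i}\ll ZJ^{1-K}. \end{equation}
Put $V=HZY$ and $U=VM_1$. Both $H$ and $\#\cD$ are $Y^{o(1)}$, and so $V=Y^{1+o(1)}$.

Say that $D,D'\in\cD$ are \textsf{linked} if $D=Ea$ and $D'=Ea'$, with $E\in\cE$, $a,a'\in\cM_K$, and $\gcd(a,a')=1$. The multisets $E,a,a'$ are then determined by $D,D'$. Given $D$, there are $O(J^K)$ possibilities for $a$ and $O(Z)$ for $a'$.

A \textsf{left vertex} is a triple $(P,D,p)$ with $D\in\cD$, $p\in\cP_1$, and $P=(P_1,P_2)=(Dpm,n')$, where $m\sim M_1$, $n'\sim M_2$. A \textsf{right vertex} is a triple $(P',D',p')$ with $D'\in\cD$, $p'\in\cP_2$, and $P'=(D'p'm',n)$, where $m'\sim M_1$, $n\sim M_2$. There are $O(xY\#\cD)$ vertices, and their points have first coordinate $\asymp U$. Form the matrix, with rows indexed by left vertices and columns by right vertices, whose entry is
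\begin{equation}\label{eq:entry} w(a)w(a')\,\kappa_2\Big(\frac{\det(P,P')}E-hap+ha'p'\Big) \end{equation}
if $D,D'$ are linked, and $0$ otherwise. The argument of $\kappa_2$ here is $ap(mn-h)-a'p'(m'n'-h)$. So the bilinear form of this matrix, evaluated at the vectors $\alpha(m)\beta(n')$ and $\alpha(m')\beta(n)$, equals $\#\cE\cdot S(\kappa_2)$. We will prove that
\begin{equation}\label{eq:goal} \#\cE\cdot S(\kappa_2)\ll LJ^{K/2}\cdot xY\#\cD. \end{equation}
By \eqref{eq:ratio}, this gives $S(\kappa_2)\ll xZYLJ^{1-K/2}$, and the proposition follows.

The \textsf{$\kappa_0$-part} and \textsf{$\kappa_1$-part} of the matrix are obtained by replacing $\kappa_2$ in \eqref{eq:entry} with $\kappa_0$ and $\kappa_1$. Both vanish unless $\det(P,P')\ll V$. The $\kappa_0$-part vanishes unless
\begin{equation}\label{eq:det} \det(P,P')=h(Dp-D'p'), \end{equation}
and the right side is nonzero because $p\nmid D'p'$. We record three crude facts.
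\begin{enumerate}
\item[(a)] A point belongs to at most $Y^{o(1)}$ vertices, since $p$ must divide its first coordinate.
\item[(b)] Given a left vertex, $D'$, and $p'$, equation \eqref{eq:det} has $O(1)$ solutions $(m',n)$. Indeed, if it is solvable then $g=\gcd(Dpm,D'p'n')\ll V$, and $m'$ is determined modulo $Dpm/g\gg M_1$.
\item[(c)] In any $xY^{1/2+o(1)}$ rows, the absolute values of the entries of the $\kappa_1$-part sum to at most $xY^{1/2+o(1)}$. Indeed, if $g=\gcd(P_1,P_2)$, then $O(V+g)$ points $P'$ have $P_1'\ll U$ and $\det(P,P')\ll V$. The sum of $g$ over all possible $P$ is $O(UM_2L)=O(xVL)$. Now use (a) and $|\kappa_1|\le Y^{-1+o(1)}$.
\end{enumerate}

\subsection{Windows}
Put $\eta=V/U^2$. If $\det(P,P')\ll V$, then the slopes $P_2/P_1$ and $P_2'/P_1'$ differ by $O(\eta)$. For $\nu\in\Z$, the $\nu$th \textsf{window} consists of the left vertices with slope in $[\nu\eta,(\nu+1)\eta)$ and the right vertices with slope within $C\eta$ of $\nu\eta$. We take the constant $C$ so large that each nonzero entry belongs to exactly one window. Each vertex lies in $O(1)$ windows.

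The points of the $\nu$th window have length $O(1)$ in the Euclidean norm given by
\[ \|v\|^2=(v_1/U)^2+\big((v_2-\nu\eta v_1)U/V\big)^2. \]
In this norm $\Z^2$ has covolume $1/V$. Let $b_1,b_2$ be a basis as in Lemma \ref{lem:gauss}, with $\det(b_1,b_2)=1$. Call the window \textsf{thin} if $\lambda_2>Y^{-1/4}$.

We first show that the thin windows contribute at most $xY^{3/4+o(1)}$ to \eqref{eq:goal}. In a thin window, the primitive vector $v=b_1$ has length $\ll Y^{1/4}/V$. So $v_1\ll M_1Y^{1/4}$, and $\det(v,P)\ll Y^{1/4}$ for every point $P$ of the window. Both coordinates of $P$ exceed $R$, and it follows that $v_1v_2\ne0$ and $v_2\ll|v_1|M_2/U$. Given $v$ and $\det(v,P)$, there are $O(U/|v_1|)$ possible $P$. So the number of points lying in thin windows is
\[ \ll\sum_{0<|v_1|\ll M_1Y^{1/4}}\frac{|v_1|M_2}U\cdot Y^{1/4}\cdot\frac U{|v_1|}\ll xY^{1/2}. \]
By (a) and (c), this disposes of the $\kappa_1$-part.

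For the $\kappa_0$-part, fix a left vertex in a thin window and put $s=\det(v,P)$. Choose $D'$ and the value $s'=\det(v,P')$, in at most $Y^{1/4+o(1)}$ ways. Insert \eqref{eq:det} into the identity $\det(P,P')v=s'P-sP'$ and compare first coordinates. This gives
\[ Dp(hv_1-s'm)=D'p'(hv_1-sm'). \]
If both sides vanish, then $s'm=sm'\ne0$, so that $\gcd(m,m')\gg RY^{-1/4}$. That is impossible, since $\gcd(m,m')$ divides the nonzero integer $\det(P,P')\ll V$. So $p'$ is one of the $O(L)$ prime factors of the nonzero integer $hv_1-s'm$. By (b), the row has at most $Y^{1/4+o(1)}$ nonzero entries in the $\kappa_0$-part, which gives the asserted bound.

Now consider a window that is not thin. Its points have the form $P=z_1b_1+z_2b_2$, with $z$ in a \textsf{box}
\[ \{z\in\Z^2\setminus\{0\}:|z_1|\le B_1,\ |z_2|\le B_2\},\qquad B_1,B_2\ge Y^{1/4},\quad B_1B_2\asymp V. \]
Here we take $B_i\asymp1/\lambda_i$ to be a power of $2$, so that there are $O(L)$ possible boxes. Note that $B_i\le Y^{3/4+o(1)}$. Let $\xi_1,\xi_2$ be the first coordinates of $b_1,b_2$. They are coprime integers in $[-U,U]$, and we have $P_1=z\cdot\xi$ and $\det(P,P')=\det(z,z')$.

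Given a box, let $\sB$ be the matrix with rows $(z,D,p)$ and columns $(z',D',p')$, where $z,z'$ are in the box, $D,D'\in\cD$, $p\in\cP_1$, and $p'\in\cP_2$. Its entries are defined as in \eqref{eq:entry}, with $\det(z,z')$ in place of $\det(P,P')$ and with the kernels extended by $0$ to nonintegers. For any $\xi\in\Z^2$, obtain $\sA(\xi)$ from $\sB$ by keeping only the rows with
\begin{equation}\label{eq:keep} Dp\mid z\cdot\xi\qquad\text{and}\qquad\gcd(\xi_1,\xi_2,Dp)=1, \end{equation}
and likewise for the columns. The matrix of our window is a submatrix of the corresponding $\sA(\xi)$. We postpone the proof of the next assertion to \S\ref{sec:sampling}.

\textbf{Claim 1.} For each box, $\|\sA(\xi)\|\ll LJ^{K/2}$ for all but $O(U^2Y^{-20})$ of the integer vectors $\xi\in[-U,U]^2$.

Consider the windows whose $\xi$ is one of the exceptions. The vectors $\xi$ and $z$ determine $P_1$. Since $\det(b_1,b_2)=1$, the pair of second coordinates of $b_1,b_2$ is determined up to adding a multiple of $\xi$. So $P_2$ is determined modulo $P_1$. Recalling that $M_1\le M_2$, we see that these windows contain
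\[ \ll L\cdot U^2Y^{-20}\cdot V\cdot(M_2/U+1)\ll LV^3Y^{-20}x\ll xY^{-16} \]
points. By (a), (b), and (c), they contribute at most $xY^{1/2+o(1)}$.

Each remaining window, having $n_1$ left and $n_2$ right vertices say, contributes $\ll LJ^{K/2}\sqrt{n_1n_2}$. Summing over the windows gives \eqref{eq:goal}.

\subsection{Proof of Claim 1}\label{sec:sampling}
To begin with, let $\xi$ be uniformly random modulo the product of all $D\in\cD$ and all primes in $\cP$. Condition on $\xi$ modulo the product of the $D$. The reductions of $\xi$ modulo the primes in $\cP$ remain independent and uniform. Let $\sB_0$ be obtained from $\sB$ by keeping the rows with $D\mid z\cdot\xi$ and $\gcd(\xi_1,\xi_2,D)=1$, and likewise for the columns. It has at most $Y^{2+o(1)}$ rows and columns. Write $\Gamma_n=\{z\in\Z^2:n\mid z\cdot\xi\}$, a lattice of index $n$ whenever $\gcd(\xi_1,\xi_2,n)=1$.

\emph{The norm of $\sB_0$.} We show that $\|\sB_0\|\ll Y$. Consider the block belonging to a linked pair $D=Ea$, $D'=Ea'$. There $z,z'\in\Gamma_E$. Apply Lemma \ref{lem:gauss} to $\Gamma_E$ with the norm $((z_1/B_1)^2+(z_2/B_2)^2)^{1/2}$. Since $\Gamma_E\supset E\Z^2$, the coordinates $(u_1,u_2)$ of $z$ in the resulting basis satisfy $|u_i|\le C_i$, where $C_1C_2\asymp ZY$ and $C_1,C_2\ge Y^{1/5}$. Moreover, $\det(z,z')/E=u_1u_2'-u_2u_1'$.

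Let $hap$ and $ha'p'$ range over all integers, which can only increase the norm of the block. The block becomes a convolution operator in this variable. By the Fourier transform, its norm is
\[ \ll\sup_\theta|\hat\kappa_2(\theta)|\,n(\theta),\qquad n(\theta):=\big\|\big(e(\theta(u_1u_2'-u_2u_1'))\big)_{u,u'}\big\|. \]
Up to the order of its columns, the last matrix is the tensor product of $(e(\theta u_1u_2'))_{u_1,u_2'}$ with its adjoint. So $n(\theta)$ is the norm of the Gram matrix of that factor. Choose a reduced fraction $b/q$ with $q\le Y/Q$ and $|\theta-b/q|\le Q/qY$. Schur's test and the usual estimate for linear exponential sums give
\[ n(\theta)\ll\sum_{|j|\le2C_2}\min\{C_1,\dist(j\theta,\Z)^{-1}\}\ll(C_2/q+1)(C_1+q\log2q). \]
If $q>Q$, this is $\ll ZYL/Q$, while $\hat\kappa_2(\theta)\ll1$. If $q\le Q$, then $\hat\kappa_2(\theta)\ll1/Q$ by \eqref{eq:hats}, while trivially $n(\theta)\ll ZY$. So every block has norm $\ll ZYL/Q$. Each $D$ is linked to $O(J^KZ)$ others, and Schur's test gives $\|\sB_0\|\ll J^KZ^2YL/Q\ll Y$.

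\emph{Three counts.} Call a row of $\sB_0$ \textsf{selected} if it satisfies \eqref{eq:keep}. This event depends only on $\xi$ mod $p$. It has probability at most $1/Y$, since $z\not\equiv0\pmod p$. The following statements hold for every $\xi$, and also with rows and columns interchanged.
\begin{enumerate}
\item[(d)] At most $Y^{3/4+o(1)}$ rows with a given $p$ are selected. Indeed, their $z$ lie on one line mod $p$, and $2B_i<p$.
\item[(e)] In the $\kappa_0$-part, a column has $O(1)$ nonzero entries in the selected rows with a given $p$. Indeed, \eqref{eq:det} gives $\det(z,z')\equiv-hD'p'\not\equiv0\pmod p$. At most one point of the line $z\cdot\xi\equiv0$ satisfies this, so $z$ is determined. Then \eqref{eq:det} determines the reduced fraction $a/a'=D/D'$, which leaves $O(1)$ choices for the multisets $a,a'$, and hence for $D$.
\item[(f)] In the $\kappa_0$-part of $\sB_0$, a row has $O(J^KY)$ nonzero entries. To see this, choose $a,a'$ in $O(J^KZ)$ ways. The map $z'\mapsto\det(z,z')/E\bmod a'$ is a homomorphism on $\Gamma_{D'}$, and by \eqref{eq:det} it must take the value $hap$, which is a unit. So the possible $z'$ lie in a coset of a lattice of index $Ea'^2$ in $\Z^2$. This index is less than $B_1$ and $B_2$, so there are $O(B_1B_2/Ea'^2)=O(Y/Z)$ such $z'$. Each determines $p'$.
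\end{enumerate}

\emph{Selecting the columns.} Let $\sB_1$ consist of the selected columns of $\sB_0$, and let $\mathsf C_{p'}$ consist of those with a given $p'$. Then $\sB_1\sB_1^*=\sum_{p'}\mathsf C_{p'}\mathsf C_{p'}^*$ is a sum of independent positive semidefinite matrices. Its expectation has norm at most $\|\sB_0\|^2/Y\ll Y$. By (e), (f), and Schur's test, the $\kappa_0$-part of $\mathsf C_{p'}$ has squared norm $O(J^KY)$. By (d), the squared entries of its $\kappa_1$-part sum to at most $Y^{2+3/4-2+o(1)}$. So by Lemma \ref{lem:chernoff}, except with probability $O(Y^3\exp(-L))$,
\[ \|\sB_1\|^2\ll LJ^KY. \]
We also apply Lemma \ref{lem:chernoff} with $n=1$, using (d), (e), and (f). With the same bound for the exceptional probability, $\sB_1$ has at most $Y^{1+o(1)}$ columns, and every row of its $\kappa_0$-part has $O(J^K+L)$ nonzero entries.

\emph{Selecting the rows.} Fix a $\sB_1$ with these three properties. Since $\cP_1$ and $\cP_2$ are disjoint, the selection of rows is independent of $\sB_1$. Let $\mathsf R_p$ consist of the selected rows of $\sB_1$ with a given $p$, so that $\sA(\xi)^*\sA(\xi)=\sum_p\mathsf R_p^*\mathsf R_p$. The expectation has norm at most $\|\sB_1\|^2/Y\ll LJ^K$. Arguing as before,
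\[ \|\mathsf R_p\|^2\ll J^K+L+Y^{3/4+1-2+o(1)}. \]
By Lemma \ref{lem:chernoff} again, there is an absolute $C_0\ge1$ such that $\|\sA(\xi)\|^2\le\Omega:=C_0L^2J^K$, except with total probability $O(Y^3\exp(-L))$. This is uniform in our initial conditioning.

\emph{Passing to $\xi\in[-U,U]^2$.} Let $k=\lceil30\log Y\rceil$, and let $\Theta(\xi)$ be the trace of $(\sA(\xi)\sA(\xi)^*)^k$. Always $\Theta(\xi)\le Y^{O(k)}=\exp(O(\sqrt L))$. So for random $\xi$ as above, $\E\,\Theta(\xi)\le Y^3\Omega^k+o(1)$.

Expanding the trace writes $\Theta(\xi)$ as a sum of $Y^{O(k)}$ terms. Each is a constant of size $\exp(O(k))$ times the indicator of $2k$ conditions \eqref{eq:keep}, and so is periodic in $\xi$ with period at most $Y^{O(k)}$. Since $U\ge\exp(L/10)$, the average of $\Theta$ over the integer vectors in $[-U,U]^2$ differs from $\E\,\Theta$ by at most $Y^{O(k)}/U=o(1)$. Finally, $\Theta(\xi)\ge\|\sA(\xi)\|^{2k}$. So by Markov's inequality, the proportion of these vectors with $\|\sA(\xi)\|^2>3\Omega$ is $\ll Y^33^{-k}\le Y^{-20}$. This proves Claim 1, and with it Proposition \ref{prop:bilinear}.\qed

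\section{Proof of Theorem \ref{thm:main}}
Put $h=1$ if $f=\phi$ and $h=-1$ if $f=\sigma$, so that $f(p)=p-h$. Take $X=N$ in \eqref{eq:params}, and put $N^*=Nq_N$, with $q_N$ as defined after \eqref{eq:pnt}. The integer $N^*$ has $O(L)$ prime factors.

We first construct an admissible pair out of shifted primes. Let $\cL$ be the set of $\ell\sim y$ that are coprime to $N^*$, have no prime factor up to $y^{1/10}$, and make $2\ell+h$ prime. Without the coprimality condition, there are $\gg y/(\log y)^2$ such $\ell$, by the linear sieve \cite[Chapter 8]{HR} and the Bombieri--Vinogradov theorem. That condition removes $O(Ly^{9/10})$ of them. So $\#\cL\gg y/(\log y)^2$.

To construct $\cP$, we work for a moment at the smaller scale $X'=2Y$, with parameters $L',y',Y'$ given by \eqref{eq:params}. Here $L'\asymp L^{1/4}$. The primes in $(y',2y']$ and in $(Y',2Y']$ that do not divide $N^*$ form an admissible pair at this scale. Let $w$ be a random multiplier for that pair. Lemma \ref{lem:main}, with $s=1$, $t=0$, $U=Y$, and Corollary \ref{cor:flat} give
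\[ \E\sum_{u\sim Y}\Lambda(u)\Lambda(2wu+h)\ge Y-O(Y(L')^{-144})\ge Y/2. \]
Fix a value of $w$ for which the sum is at least $Y/2$. Then $w=Y^{o(1)}$ and $\gcd(w,N^*)=1$. Let $\cP$ be the set of primes $p\sim Y$ such that $p\nmid N^*$ and $2wp+h$ is prime. Proper prime powers contribute only $Y^{1/2+o(1)}$ to the sum, and so $\#\cP\gg YL^{-1/2}$. Hence $(\cL,\cP)$ is admissible at scale $N$, to which we now return.

Let $r=\lfloor L^{1/8}\rfloor$. Take independent random multipliers $d_{t,i}$ for $(\cL,\cP)$, where $1\le t\le100$ and $1\le i\le r$. For $\ii=(i_1,\dots,i_{100})\in\{1,\dots,r\}^{100}$, put $d_\ii=\prod_td_{t,i_t}$, and define
\[ \Phi(u)=r^{-100}\sum_\ii\Lambda^\flat(2d_\ii u+h). \]
The following estimate is proved at the end of this section.

\textbf{Claim 2.} $\displaystyle\E\sum_{\sqrt N<u\le N}\Phi(u)^2/u\ll L^{-6}$.

With probability $1-o(1)$, the $100r(K+1)$ elements of $\cL\cup\cP$ drawn in forming the $d_{t,i}$ are distinct. By Claim 2 and Markov's inequality, we may fix an outcome in which they are distinct and
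\begin{equation}\label{eq:Phi} \sum_{\sqrt N<u\le N}\Phi(u)^2/u\le L^{-4}. \end{equation}
Define
\[ M=2\,(2^{K+1}w)^{100(r-1)}\prod_{t,i}d_{t,i},\qquad U=\frac N{3M}. \]
Then $M\le\exp(O(L^{3/8}))$, and the odd part of $M$ is coprime to $N^*$. Since $N$ is odd, $\gcd(M,N)=1$.

If $d_{t,i}=\ell_1\cdots\ell_Kp$, then
\[ 2^{K+1}wd_{t,i}=f(2\ell_1+h)\cdots f(2\ell_K+h)\,f(2wp+h). \]
For each $\ii$, the integer $M/2d_\ii$ is the product of these expressions over the pairs $(t,i)$ with $i\ne i_t$. The primes appearing as arguments of $f$ are distinct. So $M/2d_\ii=f(b_\ii)$, where $b_\ii$ is squarefree and has no prime factor exceeding $Y^2$. Consequently, if $u\sim U$ and $2d_\ii u+h$ is prime, then
\begin{equation}\label{eq:value} Mu=f(b)\qquad\text{for the squarefree integer }b=(2d_\ii u+h)\,b_\ii. \end{equation}

Apply Lemma \ref{lem:main} with $s=-M$, $t=N$, and $d=d_\ii$, noting that $\Delta=2d_\ii N+hM\ne0$. Averaging over $\ii$ and using \eqref{eq:Phi} with Cauchy--Schwarz, we obtain
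\[ r^{-100}\sum_\ii\sum_{u\sim U}\Lambda(N-Mu)\Lambda(2d_\ii u+h)\ge U-L\sum_{u\sim U}|\Phi(u)|\ge U-O(U/L). \]
Both arguments of $\Lambda$ are at most $N$, and proper prime powers contribute $O(\sqrt NL^2)=o(U)$. So there are $\gg U/L^2$ values of $u\sim U$ for which $N-Mu$ is prime and $2d_\ii u+h$ is prime for some $\ii$. By \eqref{eq:value}, each gives a different prime $p=N-Mu$ with $N=p+f(b)$. As $U/L^2\ge N\exp(-O(L^{3/8}))$, Theorem \ref{thm:main} follows.

\begin{proof}[Proof of Claim 2] It suffices to show that $\E\sum_{u\sim U_0}\Phi(u)^2\ll U_0L^{-7}$ whenever $\sqrt N\le U_0\le N$. Expand the square as a sum over pairs $\ii,\ii'$. By Lemma \ref{lem:shiu}, the pairs with $\ii=\ii'$ contribute $\ll r^{-100}U_0L^5\ll U_0L^{-7}$.

Suppose instead that $i_t\ne i_t'$ for some $t$. Write $d_\ii=d_{t,i_t}d^*$ and $d_{\ii'}=d_{t,i_t'}d^{**}$. Put $G(n)=\E\,\Lambda^\flat(2dn+h)$, with $d$ a random multiplier. The factors $d_{t,i_t}$ and $d_{t,i_t'}$ are independent of each other and of $(d^*,d^{**})$. Averaging over these two factors first, we find that
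\[ \E\sum_{u\sim U_0}\Lambda^\flat(2d_\ii u+h)\Lambda^\flat(2d_{\ii'}u+h)=\E\sum_{u\sim U_0}G(d^*u)G(d^{**}u)\le\E\sum_{u\sim U_0}G(d^*u)^2, \]
since $d^*$ and $d^{**}$ have the same distribution. Here $d^*u\asymp U_1:=U_0(ZY)^{99}$. By admissibility, $d^*$ takes any given value with probability $\ll(L/ZY)^{99}$. So the last expectation is
\[ \ll\Big(\frac L{ZY}\Big)^{99}\sum_{n\asymp U_1}G(n)^2\tau(n). \]
Over this range of $n$, Corollary \ref{cor:flat} gives $\sum G(n)^2\ll U_1L^{-290}$. Lemma \ref{lem:shiu} gives $\sum G(n)^4\ll U_1L^{19}$ and $\sum\tau(n)^4\ll U_1L^{15}$. By H\"older's inequality,
\[ \sum G(n)^2\tau(n)\le\Big(\sum G(n)^2\Big)^{1/2}\Big(\sum G(n)^4\Big)^{1/4}\Big(\sum\tau(n)^4\Big)^{1/4}\ll U_1L^{-136}. \]
Hence the pairs with $\ii\ne\ii'$ contribute at most $O(U_0L^{-37})$, and Claim 2 is proved.
\end{proof}

\end{document}
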